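# COUNTABLE EXCHANGE DOES NOT IMPLY FULL EXCHANGE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. For every infinite cardinal $\lambda$ we construct, in ZFC, an abelian group that has the $\mu$-exchange property for all $\mu<\lambda$ but not the $\lambda$-exchange property. Such modules exist over a commutative noetherian ring if and only if it is not a semilocal principal ideal ring. Over semilocal principal ideal rings, finite exchange implies full exchange.

A module $M$ has the *$\mu$-exchange property* if, whenever $M$ is a direct summand of $A=\bigoplus_{j\in J}A_j$ with $|J|\le\mu$, there are submodules $A'_j\subseteq A_j$ such that $A=M\oplus\bigoplus_{j}A'_j$. One speaks of *finite*, *countable* or *full* exchange when this holds for all finite $\mu$, for $\mu=\aleph_0$, or for all $\mu$. Crawley and Jónsson [9] introduced these conditions in 1964 and asked whether finite exchange implies full exchange.

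In 1969 Fuchs [13], extending a result of Warfield on injective modules, proved full exchange for quasi-injective modules. In 1972 Warfield [24] showed that finite exchange depends only on the endomorphism ring. In 1984 Zimmermann-Huisgen and Zimmermann [25] expressed $\mu$-exchange in terms of summable families of endomorphisms, and answered the question positively for direct sums of indecomposable modules. Positive answers followed for quasi-continuous modules [18, 21] and for modules with Dedekind-finite semiregular endomorphism ring [20]. For cohopfian modules, Nielsen [20] deduced countable exchange from finite exchange. The general question is recorded as open in [8, 16].

Our concern is whether full exchange can be reduced to the countable case, or at least tested at some fixed cardinal. The model for such a reduction is the Baer splitting problem. Eklof, Fuchs and Shelah [12] reduced it to countably generated modules. Angeleri Hügel, Bazzoni and Herbera [1] then settled that case by Mittag-Leffler conditions, using an argument of Bass [3] on maps into countable direct sums.

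We show that the exchange property admits no such reduction, even for abelian groups: it can fail for the first time at any prescribed infinite cardinal, regular or singular. In particular, countable exchange does not imply full exchange. Our groups are of the kind that gave rise to Baer's question, namely nonsplit extensions of a torsion group by a torsion-free group. We also settle the problem over every commutative noetherian ring (Theorem 4.5). Either the ring is a semilocal principal ideal ring, and finite exchange implies full exchange, or every infinite cardinal occurs as the first point of failure.

Here is the idea of the construction. We build an algebra $S$ of noncommutative series containing a summable family of variables $(x_i)_{i<\lambda}$. For each summable family of fewer than $\lambda$ elements with sum $1$, we adjoin variables and relations that solve its exchange problem. Such relations cannot be imposed freely, since an infinite system of them may contradict summability. We avoid this by decomposing vectors into elementary ones, which puts the system in triangular form with finite blocks. Each word is affected by fewer than $\lambda$ relations. It follows that, for $0\ne h\in S$, the element $x_ih$ has zero left annihilator for most $i$, and this rules out $\lambda$-exchange.

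Adjoining one-sided inverses was suggested by Ara's theorem that purely infinite simple rings are exchange rings [2]. The normal forms are an infinitary version of those of Bergman [4], with supports controlled by a duality as in Ehrhard's finiteness spaces [11]. The passage to commutative base rings uses realization methods that go back to Corner [6, 7]; see also [10].

Section 1 treats summable families over arbitrary rings. In Section 2 we construct $S$, and in Section 3 we determine its exchange properties. Section 4 deals with commutative noetherian rings.

Rings have an identity and endomorphisms act on the left. "Almost all" means all but finitely many.

## 1. SUMMABLE FAMILIES

Let $M$ be a module and $E=\operatorname{End}(M)$. A family $(z_j)_{j\in J}$ in $E$ is *summable* if each element of $M$ is killed by almost all $z_j$. Its sum is then defined pointwise. The families $(r_jz_j)$ and $(z_jr)$ are summable as well, for any $r_j,r\in E$.

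**Definition.** A *partition of unity* is a summable family $(z_j)$ with sum $1$. A *refinement* of it is a family of orthogonal idempotents $e_j\in Ez_j$ with sum $1$.

**Proposition 1.1.** ([25, Proposition 3]) *A module has the $\mu$-exchange property if and only if every partition of unity with at most $\mu$ members has a refinement.*

Thus the property is unaffected when a module over a factor ring or a localization of $R$ is viewed as an $R$-module. We also use that $M\oplus M'$ has $\mu$-exchange if and only if $M$ and $M'$ do [9], and that quasi-injective modules have full exchange [13].

We say that $M$ has *threshold* $\lambda$ if it has $\mu$-exchange for all $\mu<\lambda$ but does not have $\lambda$-exchange.

**Lemma 1.2.** *Let $(z_j)$ be a partition of unity. If there are idempotents $\pi_j\in Ez_j$ such that $(\pi_j)\colon M\to\bigoplus_j\pi_jM$ is bijective, then $(z_j)$ has a refinement.*

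PROOF. Let $h_j\colon\pi_jM\to M$ be the components of the inverse. The maps $e_j=h_j\pi_j$ are the projections of a direct decomposition of $M$, and $e_j=e_j\pi_j\in Ez_j$. ∎

The next result provides the positive part of our main theorem. Its successor step is the usual one, cf. [19, 20]. The hypothesis makes the construction converge at limit ordinals.

**Proposition 1.3.** *Let $M$ have finite exchange. Assume that for every summable sequence $(g_n)_{n\ge1}$ in $E$ and every $m\in M$ there is $n$ with $g_n\cdots g_1m=0$. Then $M$ has full exchange.*

PROOF. By König's lemma, the hypothesis implies:

$(*)$ if $(g_\alpha)_{\alpha<\beta}$ is summable and $m\in M$, then $g_{\alpha_n}\cdots g_{\alpha_1}m\neq0$ for only finitely many sequences $\alpha_1<\dots<\alpha_n<\beta$.

Let $(z_\alpha)_{\alpha<\delta}$ be a partition of unity, and put $y_\beta=\sum_{\alpha\ge\beta}z_\alpha$. We choose $g_\alpha\in Ez_\alpha$ and idempotents $\pi_\alpha\in Ez_\alpha$ recursively. Using $(*)$, set
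$$r_\beta=\sum_{n\ge0}\ \sum_{\alpha_1<\dots<\alpha_n<\beta}g_{\alpha_n}\cdots g_{\alpha_1},\qquad f_\beta=r_\beta y_\beta .$$
We require that $f_\beta$ be an idempotent with image $\bigcap_{\alpha<\beta}\operatorname{Ker}\pi_\alpha$, that $f_\beta r_\beta=r_\beta$, and that $\pi_\beta M\subseteq f_\beta M$.

We have $r_0=f_0=1$. If $\beta$ is a limit ordinal and $m\in M$, then $r_\alpha m=r_\beta m$ and $f_\alpha m=f_\beta m$ for all large $\alpha<\beta$. So the requirements on $f_\beta$ and $r_\beta$ pass to limits.

Suppose $f=f_\beta$ and $r=r_\beta$ are given. The elements $x=rz_\beta f$ and $y=ry_{\beta+1}f$ of $fEf$ have sum $f$, so they commute. As $fM$ has finite exchange, there are $a,b\in fEf$ such that $e=ax$ is idempotent and $f-e=by$. We may assume $a=ea$ and $b=(f-e)b$. Put
$$\pi_\beta=arz_\beta,\qquad g_\beta=(b-a)rz_\beta .$$
Then $\pi_\beta f=e$, and $\pi_\beta$ is a projection onto $eM$. Moreover, $r_{\beta+1}=(1+g_\beta)r=(f-e+bx)r$ has image in $(f-e)M$, and
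$$f_{\beta+1}f=(f-e+bx)y=(f-e)(y+x)=f-e .$$
Hence $f_{\beta+1}$ is a projection onto $(f-e)M=fM\cap\operatorname{Ker}\pi_\beta$, as required.

Since $f_\delta=0$, the map $\pi=(\pi_\alpha)\colon M\to\bigoplus\pi_\alpha M$ is injective. We have $\pi_\alpha\pi_\beta=0$ for $\alpha<\beta$. So the sum map $\bigoplus\pi_\alpha M\to M$ followed by $\pi$ equals $1+\nu$, where $\nu$ sends $m\in\pi_\alpha M$ to $(\pi_\beta m)_{\beta>\alpha}$. By $(*)$, $\nu$ is locally nilpotent. Thus $\pi$ is surjective, and Lemma 1.2 applies. ∎

For vector spaces we need refinements that change nothing where the given family is already orthogonal.

**Lemma 1.4.** *Let $(z_j)_{j\in J}$ be a partition of unity on a vector space $U$, and let*
$$G=\{v\in U\mid z_lz_jv=\delta_{lj}z_jv\text{ for all }l,j\}.$$
*There are linear maps $r_j\colon U\to U$ such that $r_j|_G=z_j|_G$ and $(r_jz_j)$ is a refinement of $(z_j)$.*

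PROOF. The subspace $G$ is invariant under all $z_j$. Consider the injective map $z=(z_j)\colon U\to U^{(J)}$. If $z_jv\in G\cap\operatorname{Ker}z_j$ for all $j$, then $v=\sum z_jv\in G$, so $z_jv=z_j^2v=0$ for all $j$. Therefore $\bigoplus_j(G\cap\operatorname{Ker}z_j)$ meets $z(U)$ trivially. By Zorn's lemma it extends to a complement of $z(U)$ of the form $\bigoplus_jK_j$.

Let $(r_j)\colon U^{(J)}\to U$ be the left inverse of $z$ with kernel $\bigoplus_j K_j$. Then $U=\bigoplus_j r_jU$, with projections $r_jz_j$. If $v\in G$, then $v-z_jv\in K_j$, and $z(z_jv)$ is the vector $z_jv$ placed in the $j$-th coordinate. Hence $r_jv=r_jz_jv=z_jv$. ∎

## 2. AN ALGEBRA OF SERIES

Fix a field $k$ and an infinite cardinal $\lambda$. Put $\kappa=|k|^\lambda$, so that $\kappa^\lambda=\kappa$ and $\operatorname{cf}\kappa>\lambda$. We consider finite words, including the empty word $1$, in the letters
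$$x_i\quad(i<\lambda),\qquad s_\alpha\quad(\alpha<\kappa),\qquad w_{\alpha l}\quad(\alpha<\kappa,\ l<\lambda).$$
The letters $s_\alpha$ and $w_{\alpha l}$ have *level* $\alpha$, and the $x_i$ have level $-1$. We call $q$ a *suffix* of $pq$.

**Definition.** A set $T$ of words is *thin* if it is closed under suffixes and, for each $q\in T$, only finitely many of the words $x_iq$ lie in $T$. A *series* is a $k$-valued function $f$ on words whose support meets each thin set in a finite set. We also write $f=\sum_p f(p)p$. A family of series is *null* if, for each thin set $T$, almost all its members vanish on $T$.

Finite unions of thin sets are thin. If $T$ is thin, so is $\{p\mid pq\in T\}$ for each word $q$. Hence concatenating a series with fixed words on either side gives a series. The coefficientwise sum of a null family is a series.

**Lemma 2.1.** *The support of a series has cardinality at most $\lambda$. If it is nonempty, it contains a word that is not a suffix of any other word of the support.*

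PROOF. Fix a word $q$. Suppose that for infinitely many letters $a$, none of them an $x_i$, some word of the support ends in $aq$. Choose one such word for each of these letters. Their suffixes form a thin set, a contradiction. By induction on length, the words of the support therefore have at most $\lambda$ suffixes in all.

If the second statement failed, the support would contain an infinite sequence of words, each a proper suffix of the next. Their suffixes would again form a thin set. ∎

A *rule* consists of a set $J\subseteq\lambda$ with $|J|<\lambda$, words $(u_j)_{j\in J}$, and null families $(t_j)_{j\in J}$ and $(y_j)_{j\in J}$ such that $t_j(u_l)=\delta_{jl}$. We write $Z_j=\operatorname{supp}t_j\cup\operatorname{supp}y_j$. By Lemma 2.1 there are at most $\kappa$ rules, and the levels of the letters in any one rule are bounded below $\kappa$. List the rules in a sequence of length $\kappa$ in which each occurs $\kappa$ times.

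**Construction 2.2.** We select a rule $(J_\alpha,u_{\alpha j},t_{\alpha j},y_{\alpha j})$ for each $\alpha<\kappa$, by recursion. Its purpose is to impose the relations
$$(y_{\alpha j}+s_\alpha t_{\alpha j})\,w_{\alpha l}=\delta_{jl}\qquad(j,l\in J_\alpha).\tag{1}$$
Once the rule is selected, we call the words $s_\alpha u_{\alpha j}w_{\alpha l}$, for $j,l\in J_\alpha$, *forbidden*. We also consider the following *moves* on words:

(a) $aq\to q$, where $a$ is a letter;

(b) $q\to u_{\alpha l}w_{\alpha l}q$, where $l\in J_\alpha$;

(c) $pw_{\alpha l}q\to u_{\alpha j}w_{\alpha l}q$, where $j,l\in J_\alpha$ and $p\in Z_{\alpha j}$.

The moves (b) and (c) have level $\alpha$, and the moves (a) have level $-1$.

At stage $\alpha$, let $N_\alpha$ be the set of words in letters of level $<\alpha$ that have no forbidden factor. We select the $\alpha$-th rule of the list if it satisfies the following two conditions, and the empty rule otherwise.

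(R1) $Z_j\subseteq N_\alpha$ for all $j\in J$. In particular $u_j\in N_\alpha$.

(R2) Every finite subset of $J$ lies in a finite set $F\subseteq J$ such that, for $l\in F$ and $j\in J\setminus F$, no word of $Z_j$ can be reached from $u_l$ by moves of level $<\alpha$.

Let $N=N_\kappa$ be the set of all words with no forbidden factor. We call them *normal*.

A forbidden word begins with some $s_\alpha$, ends with some $w_{\alpha l}$, and has only letters of level $<\alpha$ in between. Consequently, if $p\in N_\alpha$ and $q\in N$, then $x_iq$, $qx_i$ and $pw_{\alpha l}q$ are normal. So is $s_\alpha pw_{\alpha l}q$, provided $p$ is none of the $u_{\alpha j}$. In particular, moves preserve $N$.

For $X\subseteq N$, let $\langle X\rangle$ be the set of words reached from $X$ by finitely many moves, possibly none. We call $X$ *closed* if $X=\langle X\rangle$. Unions of closed sets are closed.

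**Lemma 2.3.** *(i) If $u\in N_\alpha$, then each word of $\langle u\rangle\cap N_\alpha$ can be reached from $u$ by moves of level $<\alpha$. So the sets $F$ in (R2) satisfy $Z_{\alpha j}\cap\langle u_{\alpha l}\rangle=\emptyset$ for $l\in F$ and $j\notin F$.*

*(ii) Let $p\in N$. A word of $\langle px_i\rangle$ that ends in an $x$-letter has the form $p'x_i$ with $p'\in\langle p\rangle$.*

PROOF. (i) Along a sequence of moves, follow the longest suffix that lies in $N_\alpha$. It changes only when the whole word lies in $N_\alpha$ and the move has level $<\alpha$.

(ii) The words $p'x_i$ with $p'\in\langle p\rangle$, together with the normal words not ending in an $x$-letter, form a closed set. ∎

The next lemma is what makes the relations (1) compatible with summability.

**Lemma 2.4.** *If $T\subseteq N$ is thin, then $\langle T\rangle$ is thin.*

PROOF. We prove by induction on $\gamma\le\kappa$ that $\langle T\rangle\cap N_\gamma$ is thin for every thin $T\subseteq N$. Fix $\gamma$ and $T$.

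In the notation of (b) and (c), put $m=w_{\alpha l}q$. We say that (b) *writes* $u_{\alpha l}$ on $m$, and that (c) writes $u_{\alpha j}$ on $m$. For any word $m$, let $U(m)$ be the set of words written on $m$ by moves that start in $\langle T\rangle$.

Suppose $x_im\in\langle T\rangle\setminus T$. In a sequence of moves from $T$ to $x_im$, take the first word with suffix $x_im$. It has the form $um'$, where $m'$ is a suffix of $m$ and $u\in U(m')$. So it suffices to show that $U(m)$ is finite for each $m\in N_\gamma$. We do this by induction on the length of $m$.

We may assume $m=w_{\alpha l}q$ with $l\in J_\alpha$, as otherwise $U(m)$ is empty. Note that $\alpha<\gamma$. Let $P$ be the set of words $p$ such that either $pm\in T$, or $pm$ is a suffix of a word $um'$ with $m'$ a proper suffix of $m$ and $u\in U(m')$. By the inner induction $P$ is thin, and by the outer induction so is $\langle P\rangle\cap N_\alpha$. Hence only finitely many of the sets $Z_{\alpha j}$ meet $\langle P\rangle$. Choose $F$ as in (R2) containing these indices $j$ and $l$, and set
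$$X=\langle P\rangle\cup\bigcup_{j\in F}\langle u_{\alpha j}\rangle .$$
This set is closed. By Lemma 2.3(i), it meets $Z_{\alpha j}$ only if $j\in F$.

We claim that $pm\in\langle T\rangle$ implies $p\in X$. We use induction on the number of moves from $T$ to $pm$. If there are none, then $p\in P$. If the last move is $apm\to pm$, then $ap\in X$, so $p\in X$. Otherwise the last move writes a word on a suffix $m'$ of $pm$, and there are three cases.

- If $m'$ is shorter than $m$, then $p\in P$.
- If $m'$ is longer than $m$, the move has the form $p'm\to pm$, where $p'\to p$ is a move. Since $p'\in X$, also $p\in X$.
- If $m'=m$, then $p=u_{\alpha j}$. Either $j=l$, or the move starts at $p'm$ with $p'\in X\cap Z_{\alpha j}$. In both cases $j\in F$.

This proves the claim. The third case now shows that $U(m)\subseteq\{u_{\alpha j}\mid j\in F\}$. ∎

Let $S$ be the space of series supported in $N$. For each nonempty closed thin set $T\subseteq N$, let $V_T$ be the vector space with basis $T$. By Lemma 2.4, restriction of functions gives
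$$S=\varprojlim V_T .$$
We give $S$ the inverse limit topology, with each $V_T$ discrete. Every series is then the limit of its finite partial sums. Put $V=\bigoplus_TV_T$.

For a letter $a$ and $n\in N$ we define $a\cdot n\in S$. If $an$ is normal, let $a\cdot n=an$. Otherwise $a=s_\alpha$ and $n=u_{\alpha j}w_{\alpha l}q$ for unique $j,l\in J_\alpha$ and $q$, and we let
$$s_\alpha\cdot n=\delta_{jl}\,q-y_{\alpha j}w_{\alpha l}q-s_\alpha(t_{\alpha j}-u_{\alpha j})w_{\alpha l}q.\tag{2}$$
The products on the right are concatenations, and all words occurring there are normal.

**Proposition 2.5.** *These formulas extend to a $k$-algebra structure on $S$, with separately continuous multiplication, for which each restriction $S\to V_T$ is a quotient map of left $S$-modules. Moreover:*

(i) *the relations (1) hold, and multiplication by $x_i$ on either side is concatenation;*

(ii) *a family in $S$ is summable on $V$ if and only if it is null, and then the two notions of sum agree;*

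(iii) *$S=\operatorname{End}_\Lambda(V)$, where $\Lambda=\operatorname{End}_S(V)$.*

PROOF. Let a letter $a$ act on $V_T$ by $n\mapsto(a\cdot n)|_T$. The word $n$ can be reached by moves from every word in the support of $a\cdot n$. Thus $(a\cdot n)|_T=0$ if $n\notin T$, and the restrictions $V_{T'}\to V_T$ commute with the letters. So letters act continuously on $S$. Words act by composition.

Since $T$ is thin, each vector of $V_T$ is killed by almost all $x_i$. Hence, for $v\in V_T$, the set $T_v=\{p\in N\mid pv\ne0\}$ is thin. For $r\in S$ we can therefore define
$$\rho(r)v=\sum_p r(p)\,pv .$$
This is a finite sum and depends only on $r|_{T_v}$. Define the product of $r,f\in S$ by $(rf)|_T=\rho(r)(f|_T)$. It is bilinear and separately continuous.

If $pn$ is normal, then $p$ acts on $n$ by concatenation. This gives the statement about $x_i$. It also gives $r1=r$, so $\rho\colon S\to\operatorname{End}_k(V)$ is injective.

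For $n\in N$, formula (2) shows that $s_\alpha$ sends the concatenation $t_{\alpha j}w_{\alpha l}n$ to $\delta_{jl}n-y_{\alpha j}w_{\alpha l}n$. Hence, as operators on $V$,
$$(\rho(y_{\alpha j})+s_\alpha\rho(t_{\alpha j}))w_{\alpha l}=\delta_{jl}.$$
Comparing this with (2), we get $\rho(a\cdot n)=a\rho(n)$ for every letter $a$ and every $n\in N$. By continuity, $\rho(af)=a\rho(f)$ for all $f\in S$. Iterating, and using continuity in the first factor, we obtain $\rho(rf)=\rho(r)\rho(f)$. So $S$ is an algebra, the $V_T$ are quotient modules, and (i) holds.

Let $1_T\in V_T$ be the empty word. Then $r1_T=r|_T$, while $rv=0$ whenever $r$ vanishes on $T_v$. This proves (ii).

Finally, let $\varphi$ commute with $\Lambda$. It preserves each $V_T$ and commutes with the restrictions. So there is $r\in S$ with $\varphi(1_T)=r1_T$ for all $T$. Any $v\in V_T$ is the image of $1_{T'}$ under an $S$-linear map $V_{T'}\to V_T$, provided $T'\supseteq T_v$. Hence $\varphi(v)=rv$. ∎

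We need two further properties of $S$. The first solves systems of fewer than $\lambda$ equations.

**Proposition 2.6.** *Let $|J|<\lambda$, let $(b_j)_{j\in J}$ and $(y_j)_{j\in J}$ be null families in $S$, and let $u_j\in N$ for $j\in J$. Assume that every finite subset of $J$ lies in a finite set $F\subseteq J$ such that*

(i) *$b_j$ and $y_j$ vanish on $\langle u_l\rangle$ for $l\in F$ and $j\notin F$;*

(ii) *the matrix $(b_j(u_l))_{j,l\in F}$ is invertible.*

*Then there are $s\in S$ and $w_l\in S$ with $(y_j+sb_j)w_l=\delta_{jl}$ for all $j,l\in J$.*

PROOF. We may assume $J\subseteq\lambda$. The column-finite matrix $B=(b_j(u_l))_{j,l\in J}$ restricts to an automorphism of each subspace $k^F\subseteq k^{(J)}$. It therefore has a column-finite inverse $C$, and $C_{mj}=0$ for $j\in F$ and $m\notin F$. Put
$$t_m=\sum_jC_{mj}b_j,\qquad y'_m=\sum_jC_{mj}y_j .$$
These families are null, and $t_m(u_l)=\delta_{ml}$. For $m\notin F$ and $l\in F$, both $t_m$ and $y'_m$ vanish on $\langle u_l\rangle$. So the rule $(J,u_m,t_m,y'_m)$ satisfies (R1) and (R2) at all large stages, and it is selected at some stage $\alpha$.

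Since $y_j+s_\alpha b_j=\sum_mB_{jm}(y'_m+s_\alpha t_m)$, the relations (1) give $(y_j+s_\alpha b_j)w_{\alpha m}=B_{jm}$. Take $s=s_\alpha$, and let $w_l$ be the finite sum $\sum_mC_{ml}w_{\alpha m}$. ∎

The second property says that the relations leave most of the variables free.

**Proposition 2.7.** *Let $0\ne h\in S$. For all $i$ outside a set of cardinality $<\lambda$, the element $x_ih$ has zero left annihilator in $S$.*

PROOF. By Lemma 2.1, choose $u\in\operatorname{supp}h$ that is a suffix of no other word of $\operatorname{supp}h$. Let $Y$ be the closed set generated by $u$ and all words $u_{\alpha j}w_{\alpha l}q$, where $j,l\in J_\alpha$ and $w_{\alpha l}q$ is a suffix of $u$. There are fewer than $\lambda$ generators, so by Lemma 2.4, $Y$ is a union of fewer than $\lambda$ closed thin sets.

The series vanishing on $Y$ form a left ideal $I$. Since $(x_ih)_{i<\lambda}$ is null, $x_ih\in I$ for all $i$ outside a set of cardinality $<\lambda$. Fix such an $i$. As $(x_ih)(x_iu)=h(u)\neq0$, we have $x_iu\notin Y$.

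For every $p\in N$ the word $px_iu$ is normal. Indeed, a forbidden factor would contain the displayed $x_i$ and end inside $u$. Then $x_iu$ would be a suffix of a generator of $Y$.

Define $\theta\colon S\to S$ by $(\theta f)(p)=f(px_iu)$. This map is well defined and continuous because, for thin $T$, the suffixes of the words in $Tx_iu$ form a thin set. We claim that
$$\theta(a\cdot n)=a\,\theta(n)\quad\text{for every letter $a$ and every }n\in N\setminus Y.$$

Suppose first that $n=px_iu$. Then $an$ is normal if and only if $ap$ is. In either case $a\cdot n$ is $a\cdot p$ followed by $x_iu$, and the claim holds.

Suppose now that $n$ does not end in $x_iu$. We must show that no word of $a\cdot n$ does. If $an$ is normal, it could end in $x_iu$ only for $n=u\in Y$. Otherwise $n=u_{\alpha j}w_{\alpha l}q$. A word in (2) could then end in $x_iu$ only if $w_{\alpha l}q$ were a suffix of $u$, which again gives $n\in Y$. This proves the claim.

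By continuity, $\theta|_I$ commutes with the letters, and hence is $S$-linear. The choice of $u$ gives $\theta(x_ih)=h(u)1$. Therefore $\theta(rx_ih)=h(u)r$ for all $r\in S$. ∎

## 3. EVERY INFINITE CARDINAL IS A THRESHOLD

We keep the notation of Section 2 and regard $S$ as the endomorphism ring of the $\Lambda$-module $V$.

**Proposition 3.1.** *Every partition of unity $(z_j)_{j\in J}$ in $S$ with $|J|<\lambda$ has a refinement.*

PROOF. Assume $J\subseteq\lambda$. By Lemma 2.3(ii), Proposition 2.6 applies with $b_j=u_j=x_j$ and $y_j=0$. It yields $s'\in S$ and $\iota_l\in S$ with $s'x_j\iota_l=\delta_{jl}$. Consequently, a finite sum $\sum\iota_lv_l$ with $v_l\in V$ vanishes only if all $v_l$ do. Now put
$$b_j=\Big(\iota_j-\sum_l\iota_lz_l\Big)z_j\in Sz_j .$$
This family is null and has sum $0$. We will find $s\in S$ such that the partition of unity $(z_j+sb_j)$ can be refined.

For $v\in V_T$, let $\sigma(v)=\{j\mid z_jv\ne0\}$, a finite set. Call $v\ne0$ *elementary* if the only linear relations among the vectors $b_jv$, $j\in\sigma(v)$, are those with all coefficients equal.

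**Step 1.** *Every $v\in V_T$ is a sum of elementary vectors.*

Suppose that $v\ne0$ is not elementary. Adding a constant to the coefficients and rescaling, we find a relation $\sum_{j\in\sigma(v)}c_jb_jv=0$ in which both $0$ and $1$ occur as coefficients. Put $c_j=0$ for $j\notin\sigma(v)$, and let $v'=\sum c_jz_jv$. The relation reads
$$\sum_l\iota_l(c_lz_lv-z_lv')=0 .$$
Hence $z_lv'=c_lz_lv$ for all $l$. So $\sigma(v')$ and $\sigma(v-v')$ are proper subsets of $\sigma(v)$, and we conclude by induction on $|\sigma(v)|$.

Consider the finest partition of $J$ such that each set $\sigma(v)$, with $v$ elementary in some $V_T$, lies in one class. For a class $C$, put $f_C=\sum_{j\in C}z_j$. It fixes the elementary vectors with $\sigma(v)\subseteq C$ and kills the others. By Step 1, the $f_C$ are orthogonal idempotents with sum $1$, and
$$z_jf_C=z_j\ \ (j\in C),\qquad z_jf_C=0\ \ (j\notin C).\tag{3}$$
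Choose an element $j_C$ in each class. Let $J_0$ be the set of these elements, and let $J'=J\setminus J_0$.

**Step 2.** *There are $s\in S$ and $h_l\in S$ with $(z_j+sb_j)h_l=\delta_{jl}$ for $j,l\in J'$.*

Choose elementary vectors $v_\xi\in V_{T_\xi}$ by transfinite recursion, for as long as possible, so that $\sigma(v_\xi)$ meets both $J_0\cup\bigcup_{\eta<\xi}\sigma(v_\eta)$ and its complement. Let $D_\xi$ be the part of $\sigma(v_\xi)$ in the complement. When the process stops, the set covered is a union of classes and contains $J_0$, so it is $J$. Thus the nonempty finite sets $D_\xi$ partition $J'$, and the process stops at an ordinal below $\lambda$.

As $D_\xi$ is a proper subset of $\sigma(v_\xi)$, the vectors $b_jv_\xi$, $j\in D_\xi$, are linearly independent. Choose words $p_l\in T_\xi$, $l\in D_\xi$, such that the matrix
$$\big((b_jv_\xi)(p_l)\big)_{j,l\in D_\xi}\tag{4}$$
is invertible. Choose $\varepsilon_\xi\in S$ with $\varepsilon_\xi|_{T_\xi}=v_\xi$, and set
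$$d=\sum_\xi\varepsilon_\xi x_\xi,\qquad u_l=p_lx_\xi\quad(l\in D_\xi).$$
For $r\in S$, the series $rd$ is supported on words ending in an $x$-letter, and $(rd)(px_\xi)=(rv_\xi)(p)$ for $p\in T_\xi$. By Lemma 2.3(ii), it follows that
$$z_jd\text{ and }b_jd\text{ vanish on }\langle u_l\rangle\quad\text{if }l\in D_\xi\text{ and }j\notin\sigma(v_\xi).\tag{5}$$

Consider the finite unions $F$ of sets $D_\xi$ such that $D_\xi\subseteq F$ implies $\sigma(v_\xi)\cap J'\subseteq F$. They are closed under finite unions. Since $\sigma(v_\xi)\cap J'$ is a finite subset of $\bigcup_{\eta\le\xi}D_\eta$, induction on $\xi$ shows that they cover $J'$. For such an $F$, the matrix $((b_jd)(u_l))_{j,l\in F}$ is block triangular by (5), with the invertible diagonal blocks (4).

So Proposition 2.6 applies to $(b_jd)_{j\in J'}$ and $(z_jd)_{j\in J'}$. It gives $(z_j+sb_j)dw_l=\delta_{jl}$, and we take $h_l=dw_l$.

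**Step 3.** *The family $(z_j)$ has a refinement.*

Put $\tau_j=z_j+sb_j\in Sz_j$ for all $j\in J$. Then $\sum\tau_j=1$, and (3) holds with $\tau_j$ in place of $z_j$. Hence $\sum_{j\in C}\tau_j=f_C$.

Write $C'=C\cap J'$. For $l\in C'$ we may replace $h_l$ by $f_Ch_l$ without affecting Step 2. Set
$$g_C=f_C-\sum_{l\in C'}h_l\tau_l\in f_CSf_C .$$
Then $\tau_jg_C=0$ for $j\in C'$. So the elements
$$e_l=(h_l+g_C)\tau_l\in Sz_l\qquad(l\in C')$$
are orthogonal idempotents of $f_CSf_C$. The complementary idempotent in this ring is
$$e_{j_C}=f_C-\sum_{l\in C'}e_l=g_C\Big(f_C-\sum_{l\in C'}\tau_l\Big)=g_C\tau_{j_C}\in Sz_{j_C}.$$
Taking all classes together, we obtain a refinement $(e_j)_{j\in J}$. ∎

**Proposition 3.2.** *The partition of unity formed by the $x_i$, $i<\lambda$, and $1-\sum_ix_i$ has no refinement.*

PROOF. Suppose that the elements $r_ix_i$ and $r(1-\sum_ix_i)$ form a refinement, and let $h$ be a nonzero member of it. Then $r_ix_ih=0$ for all $i$, with at most one exception. By Proposition 2.7, $r_m=0$ for some $m<\lambda$. Hence
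$$1=r-\sum_irx_i+\sum_{i\ne m}r_ix_i .$$
Comparing the coefficients of the words $x_m^n$ gives $r(1)=1$ and $r(x_m^{n+1})=r(x_m^n)$ for all $n\geq 0$. So the support of $r$ contains the infinite thin set $\{x_m^n\mid n\ge0\}$, a contradiction. ∎

Thus the $\Lambda$-module $V$ has threshold $\lambda$. To replace $\Lambda$ by a ring that does not depend on $\lambda$, we use a known consequence of the work of Corner, Shelah, and Göbel and May [7, 23, 15]. We include a short proof, based on a prediction argument in the manner of Shelah's Black Box.

**Lemma 3.3.** *There are $k$-vector spaces $F$ of arbitrarily large dimension with a countable set of operators whose commutant in $\operatorname{End}_k(F)$ is $k$.*

PROOF. Let $\nu=\nu^{\aleph_0}\ge|k|$, and let $F$ have as a basis the set $\nu^{<\omega}\cup\nu^\omega$ of finite and infinite sequences in $\nu$. Fix a surjection $\pi\colon\nu\to F$. Define operators $g$ and $h_n$, $n\ge1$, that kill finite sequences and satisfy $g\eta=\pi(\eta(0))$ and $h_n\eta=\eta|n$ for $\eta\in\nu^\omega$.

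Say that $\eta\in\nu^\omega$ *predicts* a vector $v$ in the span of $\nu^\omega$ if $h_nv=\pi(\eta(n))$ for all $n\ge1$. There is at most one such $v$, since distinct infinite sequences have distinct restrictions for large $n$. Put $A(\eta)=\operatorname{supp}v\setminus\{\eta\}$ if $v$ exists, and $A(\eta)=\emptyset$ otherwise.

Join each $\eta$ to the elements of $A(\eta)$. Every nonempty finite subgraph on vertices with $|A(\eta)|=d$ has a vertex of degree at most $2d$. So these subgraphs are $(2d+1)$-colourable, and by compactness [5] so is the graph on all such vertices. Using disjoint sets of colours for different $d$, we colour the whole graph properly with countably many colours. Add to our operators the coordinate projections onto the colour classes.

Let $\varphi$ commute with all these operators, and let $f\in F$. Choose $\eta$ recursively with $\pi(\eta(0))=f$ and $\pi(\eta(n))=\varphi(\eta|n)$ for $n\geq1$. Then $\varphi\eta$ is supported in the colour class of $\eta$, and $\eta$ predicts it. Hence $\varphi\eta\in k\eta$, and $\varphi f=g\varphi\eta\in kf$. As $f$ was arbitrary, $\varphi$ is a scalar. ∎

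**Theorem 3.4.** *For every field $k$ and every infinite cardinal $\lambda$, the free algebra $k\langle\gamma_1,\gamma_2,\dots\rangle$ has a module $W$ with threshold $\lambda$.*

PROOF. Take $F$ as in Lemma 3.3 with $\dim F\ge|\Lambda|$, and a surjection $e\mapsto a_e$ from a basis of $F$ onto $\Lambda$. Let $W=V\otimes_kF$. Let the $\gamma_m$ act as the operators coming from $F$ together with the operator $v\otimes e\mapsto a_ev\otimes e$.

Let $\varphi$ commute with the operators coming from $F$. Its matrix entries with respect to a basis of $V$ are scalars, so $\varphi=\psi\otimes1$. It commutes with the last operator if and only if $\psi\in\operatorname{End}_\Lambda(V)=S$. Thus $W$ has endomorphism ring $S$, with the same summable families and sums as $V$. Apply Propositions 1.1, 3.1 and 3.2. ∎

## 4. MODULES OVER COMMUTATIVE NOETHERIAN RINGS

Let $W$ and $S=\operatorname{End}(W)$ be as in Theorem 3.4. We say that a module $M$, with $E=\operatorname{End}(M)$, *lifts* $S$ if there is a ring homomorphism $E\to S$, $\varphi\mapsto\bar\varphi$, that preserves summable families and their sums, and such that every summable family in $S$ is the image of a summable family in $E$.

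**Lemma 4.1.** *If $M$ lifts $S$, then $M$ does not have $\lambda$-exchange. Moreover, for every partition of unity $(z_j)$ in $E$ with fewer than $\lambda$ members, there is a partition of unity $(a_j)$ with $a_j\in Ez_j$ such that the $\bar a_j$ are orthogonal idempotents.*

PROOF. Lift the family of Proposition 3.2, and change one member by an element of the kernel so that the sum is $1$. A refinement of this family would map to a refinement in $S$.

For the second statement, choose $r_j\in E$ such that $(\bar r_j\bar z_j)$ refines $(\bar z_j)$. Put $a_j=r_jz_j+(1-\sum_lr_lz_l)z_j$. ∎

We begin with mixed modules lying between the sum and the product of their primary components. Groups of this kind are studied in [14]. Encoding operators by a transcendental element is an idea of Corner [6].

**Proposition 4.2.** *Let $R$ be a Dedekind domain with infinitely many maximal ideals. For every infinite $\lambda$ there is a reduced $R$-module $M$ with threshold $\lambda$ such that its torsion submodule $t(M)$ is semisimple and $M/t(M)$ is divisible.*

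PROOF. Let $Q$ be the field of fractions of $R$. Choose distinct maximal ideals $\mathfrak p_n$, $n\in\mathbb N$, and put
$$k_n=R/\mathfrak p_n,\qquad P=\prod_nk_n,\qquad K=P\Big/\bigoplus_nk_n .$$
A nonzero element of $R$ lies in only finitely many $\mathfrak p_n$, so $K$ is a $Q$-algebra.

Choose a sequence $(c_n)$ in $R$ that takes infinitely many values, each infinitely often, and let $\xi\in K$ be its class. If a polynomial over $R$ vanishes at $\xi$, its value at each $c_n$ lies in infinitely many maximal ideals and is therefore zero. So $\xi$ is transcendental over $Q$.

Take $W$ as in Theorem 3.4 for $k=Q$, with basis $X$. In $K\otimes_QW=K^{(X)}$ consider the $Q$-subspace
$$W'=W\oplus\xi W\oplus\bigoplus_{m\ge1}\{\xi^{4m-1}v+\xi^{4m+1}\gamma_mv\mid v\in W\}.$$
Let $M$ be its preimage in $P^{(X)}$, and put $M_n=k_n^{(X)}$. Then
$$t(M)=\bigoplus_nM_n\subseteq M\subseteq\prod_nM_n,\qquad M/t(M)=W'.$$
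In particular, $M$ is reduced.

**Step 1.** *$M$ lifts $S$.*

The kernel of the projection $M\to M_n$ is $\mathfrak p_nM$, because $W'$ and the $M_{n'}$ with $n'\ne n$ are $\mathfrak p_n$-divisible. So each $\varphi\in E$ acts coordinatewise and extends to a $P$-linear endomorphism of $\prod M_n$. This extension preserves $P^{(X)}$, since $X\subseteq M\subseteq P^{(X)}$. It therefore induces a $K$-linear endomorphism $\psi$ of $K\otimes_QW$ that preserves $W'$.

For $v\in W$, both $\psi v$ and $\xi\psi v$ lie in $W'$. The exponents of $\xi$ occurring in $W'$ are among $0,1,3,5,\dots$, so $\psi v\in W$. The invariance of $W'$ now gives $\psi\gamma_m=\gamma_m\psi$ on $W$ for all $m$. Put $\bar\varphi=\psi|_W\in S$. This defines a ring homomorphism that preserves summable families and sums. Its kernel is $\operatorname{Hom}(M,t(M))$.

Choose a map of sets $Q\to P$ that lifts $Q\to K$ and sends $0$ to $0$. Apply it to the entries of the matrix of $r\in S$ in the basis $X$. The resulting endomorphism of $P^{(X)}$ preserves $M$ and maps to $r$. It kills each basis vector killed by $r$, so summable families lift to summable families.

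**Step 2.** *$M$ has $\mu$-exchange for $\mu<\lambda$.*

By Lemma 4.1, it suffices to refine a partition of unity $(a_j)$ for which the $\bar a_j$ are orthogonal idempotents. Apply Lemma 1.4 to its restriction to each $M_n$. We obtain subspaces $G_n\subseteq M_n$ and operators $r_{jn}$. Let $r_j=(r_{jn})_n$ act on $\prod M_n$.

Let $m=(m_n)\in M$. The elements $a_la_jm-\delta_{lj}a_jm$ are torsion, and they vanish for almost all pairs $(l,j)$. Hence $m_n\in G_n$ for almost all $n$, so that $r_jm-a_jm\in\bigoplus M_n$. This shows that $r_j$ preserves $M$. The family $(r_ja_j)$ is summable in $E$. It consists of orthogonal idempotents with sum $1$, because this holds in each coordinate. ∎

Next we use representations of the Kronecker quiver. That its infinite-dimensional representations behave wildly is well known, see [22].

**Proposition 4.3.** *Let $R$ be a commutative ring with a maximal ideal $\mathfrak m$ such that $\dim_{R/\mathfrak m}\mathfrak m/\mathfrak m^2\ge2$. For every infinite $\lambda$ there is an $R$-module with threshold $\lambda$.*

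PROOF. Passing to a factor ring, assume that $\mathfrak m^2=0$ and that $\mathfrak m$ has a basis $a,b$ over $k=R/\mathfrak m$. Take $W$ as in Theorem 3.4. Adding two operators, we may assume $\gamma_1=0$ and $\gamma_2=1$. In $H=W\oplus W$ let $H_0=0\oplus W$, and let $H_m$ be the graph of $\gamma_m$ for $m\ge1$.

Choose distinct monic irreducible polynomials $q_m\in k[t]$, $m\geq0$. Let $P_m\subseteq k(t)$ be the space of proper fractions whose denominator is a power of $q_m$. Inside $H\otimes_kk(t)$ put
$$U_1=\bigoplus_mH_m\otimes P_m,\qquad U_0=H\oplus U_1=U_1+tU_1 .$$

**Step 1.** *The linear maps $\varphi\colon U_0\to U_0$ with $\varphi U_1\subseteq U_1$ and $\varphi(tu)=t\varphi(u)$ for $u\in U_1$ are exactly those induced by $S$.*

Elements of $S$ induce such maps. Conversely, let $\varphi$ be given. Let $h\in H_m$, and let $q$ be a positive power of $q_m$. Then $\varphi(ht^i/q)=t^i\varphi(h/q)$ for $i\le\deg q$. Hence $\varphi(h)=q\varphi(h/q)$, and $\varphi(hf)=f\varphi(h)$ for all $f\in P_m$. In particular, $\varphi$ is determined by $\varphi|_H$.

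Elements of the image of $U_0$ in $(H/H_m)\otimes k(t)$ have no pole at $q_m$. Since $\varphi(h)/q_m^n\in U_0$ for all $n$, we get $\varphi(H_m)\subseteq H_m\otimes k(t)$. The cases $m=0,1,2$ show that $\varphi(v,v')=(\psi v,\psi v')$ for a linear map $\psi\colon W\to W\otimes k(t)$.

Both $(\psi v,0)$ and $(0,\psi v)$ lie in $U_0$. So the component $c$ of $\psi v$ in $W\otimes P_m$ satisfies $(c,0),(0,c)\in H_m\otimes P_m$, which forces $c=0$. Thus $\psi W\subseteq W$. As $\varphi$ preserves the graphs $H_m$, we have $\psi\in S$.

**Step 2.** *Construction of the module.*

Let $F$ be a free $R$-module with $F/\mathfrak mF=U_1$. Identify $\mathfrak mF=aF\oplus bF$ with $U_1\oplus U_1$. Let $L\subseteq\mathfrak mF$ be the kernel of $(u,u')\mapsto u+tu'$, and put $M=F/L$. Then $M/\mathfrak mM=U_1$ and $\mathfrak mM=U_0$, and $a$ and $b$ induce the inclusion and multiplication by $t$.

Step 1 gives a ring homomorphism $E\to S$ that preserves summable families and sums. Its kernel $\operatorname{Hom}(M,\mathfrak mM)$ has square zero. Given $r\in S$, lift its matrix on $U_1$ entrywise to $F$, lifting $0$ to $0$. The result preserves $L$, and summability is preserved. So $M$ lifts $S$.

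Let $(z_j)$ and $(a_j)$ be as in Lemma 4.1. Then $\pi_j=3a_j^2-2a_j^3\in Ez_j$ is an idempotent with $\bar\pi_j=\bar a_j$. The map $M\to\bigoplus\pi_jM$ induces isomorphisms on $M/\mathfrak mM$ and on $\mathfrak mM$, so it is bijective. Now apply Lemma 1.2. ∎

Over a discrete valuation ring the outcome is different. Step 1 below is a variant of the argument of Bass used in [1, Theorem 1.3]. For the standard facts on torsion modules we refer to [17].

**Proposition 4.4.** *Over a discrete valuation ring, every module with finite exchange has full exchange.*

PROOF. Let $p$ be a uniformizer and let $M$ have finite exchange. Divisible modules are injective, so we may assume that $M$ is reduced. Then
$$\operatorname{Hom}(M,pM)\text{ is contained in the Jacobson radical of }E.\tag{6}$$
Indeed, let $g$ lie in this ideal, and choose an idempotent $e\in Eg$ with $1-e\in E(1-g)$. Then $eM$ is divisible, so $e=0$ and $1-g$ is left invertible.

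**Step 1.** *If $M$ is torsion-free, it has full exchange.*

We verify the hypothesis of Proposition 1.3. Let $(g_n)$ be summable, and put $K_n=\bigcup_{l\ge n}\operatorname{Ker}(g_l\cdots g_n)$. Suppose that there is $m_0\notin K_1$.

If $m_{n-1}\notin K_n$, then $pg_nm_{n-1}\notin K_{n+1}$, since $M$ is torsion-free. So we can choose $c_n\in\{0,1\}$ recursively such that
$$m_n=(1+c_npg_n)m_{n-1}\notin K_{n+1}.$$
By (6), $v_n=(1+c_npg_n)^{-1}$ exists, and $v_n-1\in pEg_n$. Hence
$$u=1+\sum_nv_1\cdots v_{n-1}(v_n-1)$$
lies in $1+pE$ and is invertible. Put $m=u^{-1}m_0$. For large $n$ we have $m_0=v_1\cdots v_nm$, that is, $m=m_n$. Then $g_{n+1}m\ne0$ for all large $n$, contrary to summability.

Now let $M$ be any reduced module with finite exchange, and let $(z_j)_{j\in J}$ be a partition of unity. For each finite $F\subseteq J$ put $y_F=\sum_{j\notin F}z_j$. Choose orthogonal idempotents $e_{F,j}\in Ez_j$, $j\in F$, and $f_F\in Ey_F$ with sum $1$.

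**Step 2.** *For some $F$, the torsion submodule of $f_FM$ is bounded.*

Suppose not. Then each $f_FM$ has torsion cyclic summands of arbitrarily large length. We choose finite sets $\emptyset=F_0\subseteq F_1\subseteq\cdots$ and nonzero torsion cyclic modules $C_n=Rc_n$ of strictly increasing lengths as follows. Let $C_n$ be a summand of $f_{F_{n-1}}M$, and let $F_n$ contain all $j$ with $z_jc_n\ne0$.

There is $r_n\colon M\to C_n$ with $r_ny_{F_{n-1}}c_n=c_n$. The maps
$$\pi_n=r_n\sum_{j\in F_n\setminus F_{n-1}}z_j$$
are summable, and they satisfy $\pi_nc_n=c_n$ and $\pi_nc_l=0$ for $l<n$. So, with $C=\bigoplus C_n$, the composite $C\to M\to C$ of the sum map and $(\pi_n)$ is an automorphism. Hence $C$ is isomorphic to a summand of $M$ and satisfies (6).

Choose embeddings $C_n\to pC_{n+1}$, and let $g\colon C\to pC$ be the resulting shift. Then $c_1$ is not in the image of $1-g$, which contradicts (6).

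**Step 3.** *The family $(z_j)$ has a refinement.*

Take $F$ as in Step 2, and write $f=f_F=ry_F$ with $r=fr$. The module $fM$ is the direct sum of a bounded module and a torsion-free module. A bounded module is a finite direct sum of quasi-injective modules $(R/p^nR)^{(I)}$. By Step 1, $fM$ therefore has full exchange.

Refine the partition of unity $(rz_jf)_{j\notin F}$ on $fM$ to idempotents $\varepsilon_j=a_jrz_jf$, where $a_j=\varepsilon_ja_j$. Put $\pi_j=a_jrz_j$ for $j\notin F$; this is a projection onto $\varepsilon_jM$. Put $\pi_j=e_{F,j}$ for $j\in F$. The map $M\to\bigoplus_{j\in J}\pi_jM$ carries $fM$ isomorphically onto $\bigoplus_{j\notin F}\pi_jM$, and it induces an isomorphism on the quotients. Lemma 1.2 completes the proof. ∎

Combining these results gives our main theorem.

**Theorem 4.5.** *Let $R$ be a commutative noetherian ring and let $\lambda$ be an infinite cardinal. The following statements are equivalent.*

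(1) *$R$ is a semilocal principal ideal ring.*

(2) *Every $R$-module with the finite exchange property has the full exchange property.*

(3) *Every $R$-module with the $\mu$-exchange property for all $\mu<\lambda$ has the $\lambda$-exchange property.*

PROOF. (1) $\Rightarrow$ (2). The ring $R$ is a finite product of semilocal principal ideal domains and local artinian principal ideal rings, and we may treat the factors separately. Over a local artinian principal ideal ring, every module is a finite direct sum of quasi-injective modules $(R/\mathfrak m^n)^{(I)}$, so it has full exchange.

Let $R$ be a semilocal principal ideal domain that is not a field, with primes $p_1,\dots,p_n$. Let $M$ have finite exchange. Write $1=\sum a_i$ in $R$, where $a_i$ is divisible by all $p_j$ with $j\ne i$, and let $(e_i)$ be a refinement of $(a_i)$ in $E$. Then $a_i$ acts invertibly on $e_iM$, so $e_iM$ is a module over the discrete valuation ring $R_{(p_i)}$. By Proposition 4.4 each $e_iM$ has full exchange, and hence so does $M$.

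(2) $\Rightarrow$ (3) is clear.

(3) $\Rightarrow$ (1). By Proposition 4.3, $\dim\mathfrak m/\mathfrak m^2\le1$ for every maximal ideal $\mathfrak m$. So each $R_{\mathfrak m}$ is a discrete valuation ring or an artinian principal ideal ring. It follows that $R$ is a finite product of Dedekind domains and local artinian principal ideal rings. By Proposition 4.2, the Dedekind factors are semilocal, and hence they are principal ideal domains. ∎

For $R=\mathbb Z$, Proposition 4.2 gives the examples announced in the introduction.

**Corollary 4.6.** *For every infinite cardinal $\lambda$ there is a reduced abelian group that has the $\mu$-exchange property exactly for $\mu<\lambda$. In particular, there is an abelian group with the countable exchange property but without the $\aleph_1$-exchange property, and there is no cardinal $\mu$ for which $\mu$-exchange implies full exchange.*
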